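\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cM}{\mathcal M}\newcommand{\tJ}{\widetilde J}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Spin}{\mathrm{Spin}}\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{inner}{Theorem}
\newenvironment{restated}[1]{\renewcommand\theinner{#1}\inner}{\endinner}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

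\title{On a question of Gross about $p$-adic Gelfand pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The method of Gelfand and Kazhdan bounds the product of the multiplicities of a representation and of its contragredient. Gross left open whether this bound implies multiplicity one. We prove that it does for every symmetric pair over a $p$-adic field, and that it need not for a general unimodular algebraic subgroup. The proof uses no automorphism realizing the contragredient. Instead, we construct for every reductive $p$-adic group a functor that plays the role of the Cartan involution, and we show that it preserves the completed Schwartz space of the symmetric pair. As an application, we obtain multiplicity one for linear periods of arbitrary block sizes over $p$-adic division algebras, and for the $p$-adic pairs $(E_6,F_4)$ and $(F_4,\Spin_9)$.
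\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a reductive group over a local field and $H$ a closed subgroup. For an irreducible representation $\pi$ of $G$, put $m(\pi)=\dim\Hom_H(\pi,\C)$. One calls $(G,H)$ a Gelfand pair if $m(\pi)\le1$ for all $\pi$. The main tool for proving this is the method of Gelfand and Kazhdan \cite{GK}, which studies $H$-bi-invariant distributions on $G$. A distribution attached to $\pi$ is built from two invariant forms, one on $\pi$ and one on its contragredient $\pi^\vee$. The method therefore gives only
\begin{equation}\label{eq:gross}
m(\pi)\,m(\pi^\vee)\le1 .
\end{equation}
Gross \cite[\S4]{Gro} took \eqref{eq:gross} as his definition and left open whether it amounts to multiplicity one.

The gap is usually closed by an automorphism of $G$ that preserves $H$ and carries every $\pi$ to $\pi^\vee$. Rubio \cite{Rub} treated complex groups in this way and proposed the case of other fields as a problem. His aim was van Dijk's conjecture on complex symmetric pairs, which has since been settled by Li, Xiao and Yu \cite{LXY} and by Ge \cite{Ge}.

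Over a $p$-adic field, automorphisms realizing the contragredient exist for $\GL_n$ and the usual classical groups \cite{GK,MVW}. They do not exist for most quaternionic classical groups \cite{LST}, for $\GL_n$ over a division algebra of degree at least three, or for $F_4$. In such cases the gap has been closed only for particular pairs, as in \cite{BM,ALMSY}; see also \cite[Rem.~4.5]{Zha}.

In this paper the base field is any finite extension of $\mathbb Q_p$. Our main result answers the question of Gross for all symmetric pairs.

\begin{restated}{\ref{thm:main}}
Let $G$ be connected reductive and $H=G^\theta$ for an involution $\theta$. If $m(\pi)\le1$ for all irreducible unitary $\pi$, then $m(\pi)=m(\pi^\vee)$ for all irreducible $\pi$. In particular, $(G,H)$ is a Gelfand pair if and only if \eqref{eq:gross} holds for all irreducible $\pi$.
\end{restated}

Secondly, we show that the answer is negative for general subgroups, even when $H\backslash G$ has an invariant measure.

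\begin{restated}{\ref{thm:counter}}
The group $\PGL_3\times\PGL_9$ has a unimodular algebraic subgroup for which \eqref{eq:gross} always holds, although $m(\pi)=2$ for some irreducible $\pi$.
\end{restated}

The proof of Theorem \ref{thm:main} replaces the missing automorphism by a functor. In Theorem \ref{thm:cartan} we construct, for every reductive $p$-adic group, a covariant autoequivalence $\Theta$ of the category of representations of finite length. It sends each irreducible representation to its Hermitian dual, and it exchanges induction from opposite parabolic subgroups. We then use the Paley--Wiener theorem of Delorme, Harinck and Sakellaridis \cite{DHS} to describe the completions of $C_c^\infty(H\backslash G)$ by induced representations and intertwining operators, and we check that $\Theta$ respects this description.

The idea of comparing Hermitian duality with a Cartan involution comes from Adams, van Leeuwen, Trapa and Vogan \cite{ALTV}. Its analogue for graded Hecke algebras is due to Barbasch and Ciubotaru \cite{BC}. The passage from $p$-adic groups to such algebras follows Lusztig \cite{Lus}, Heiermann \cite{Hei} and Solleveld \cite{Sol22}. We redo it because we need all parabolic subgroups at once.

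Finally, Theorem \ref{thm:main} turns the criterion of Aizenbud and Gourevitch \cite{AG} into a criterion for multiplicity one over $p$-adic fields. We give three instances.

\begin{restated}{\ref{thm:examples}}
The pairs $(\GL_{a+b}(D),\GL_a(D)\times\GL_b(D))$, for any central division algebra $D$ and any $a,b$, and the pairs $(E_6,F_4)$ and $(F_4,\Spin_9)$, with $E_6$ simply connected, are Gelfand pairs.
\end{restated}

The first case is due to Jacquet and Rallis \cite{JR} when $D$ is commutative. For general $D$ it was known for nearly equal blocks, and for unitary representations \cite{Zha,ALMSY}. We do not settle the question of Gross for reductive subgroups that are not symmetric, nor the equality $m(\pi)=m(\pi^\vee)$ for symmetric pairs with higher unitary multiplicities.

Section 2 fixes notation and Section 3 constructs $\Theta$. Section 4 describes the Schwartz space, and Section 5 proves the main theorem. The counterexample is in Section 6 and the applications are in Section 7.

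\section{Gelfand properties and formal families}

\subsection{Three Gelfand properties}
Let $F$ be a finite extension of $\mathbb Q_p$ and $G$ a connected reductive $F$-group. We identify groups with their $F$-points. Representations are smooth and complex, and $\pi^h=\overline{\pi^\vee}$ is the Hermitian dual.

\begin{definition}[\cite{AGS}]
The pair $(G,H)$ satisfies GP1 if $m(\pi)\le1$ for all irreducible $\pi$. It satisfies GP2 if \eqref{eq:gross} holds for all irreducible $\pi$, and GP3 if $m(\pi)\le1$ for all irreducible unitary $\pi$.
\end{definition}

Complex conjugation gives $m(\pi^h)=m(\pi^\vee)$. Hence GP1 implies GP2, and GP2 implies GP3.

\subsection{Induced representations}
Fix a maximal split torus $A_0$ and a special maximal compact subgroup $K$ in good position. The normalizer $N_K$ of $A_0$ in $K$ maps onto the Weyl group. A Levi subgroup is semistandard if it contains $A_0$.

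For a Levi subgroup $L$, let $A_L$ be its split centre and $\cP(L)$ the set of parabolic subgroups with Levi factor $L$. The opposite of $Q=LU_Q$ is $\bar Q$. We give $\fa_L^*=\Hom_F(L,\mathbb G_m)\otimes\R$ a Weyl-invariant inner product. Each $\lambda\in\fa_{L,\C}^*$ defines an unramified character $e^\lambda$, and $\tau_\lambda=\tau\otimes e^\lambda$.

We write $I_Q$ and $r_Q$ for normalized induction and the normalized Jacquet functor, and $J_{Q'|Q}$ for the standard intertwining operators \cite{Wal}. For $g\in G$ and an isomorphism $\varphi\colon g\tau\to\tau'$, left translation followed by $\varphi$ is a map
\[\ell(g,\varphi)\colon I_Q\tau\to I_{gQ}\tau',\qquad gQ:=gQg^{-1}.\]
For semistandard $L$, we choose measures so that the operators $J_{Q'|Q}$ multiply along minimal galleries and commute with translation by $N_K$.

Let $\fb\subseteq\fa_L^*$ be a real subspace and $\nu\in\fb$. Let $\cO_\nu$ be the ring of formal power series on $\fb_\C$ centred at $\nu$, and $\cK_\nu$ its fraction field. The \emph{formal family} $\tau\otimes\cO_\nu$, on which $L$ acts by $\tau_\lambda$, is an inverse limit of representations of finite length. Exact functors extend to such limits. The maps $\ell(g,\varphi)$ extend semilinearly to formal families. A map between families is \emph{meromorphic} if it is defined after tensoring the target with the fraction field, and \emph{regular} if it has no denominator.

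\section{A Cartan involution for $p$-adic groups}

\subsection{Normalization and statement}
Let $M$ be semistandard and $\rho$ an irreducible unitary cuspidal representation of $M$. A reduced root $\alpha$ of $A_M$ determines a Levi subgroup $M_\alpha$ in which $M$ is maximal. The product of the two intertwining operators of $M_\alpha$ at $\rho_\lambda$ is a function $j_\alpha$ of $t_\alpha=\langle\lambda,\alpha\rangle$, positive on the imaginary axis.

Let $\Sigma_\rho$ be the set of $\alpha$ for which $j_\alpha$ has a pole at $0$. We use the following results of Harish-Chandra and Silberger \cite{Sil}; see \cite[IV]{Wal} and \cite[\S1]{Hei}.
\begin{itemize}
\item If $\alpha\notin\Sigma_\rho$, both operators are regular and invertible for all real $t_\alpha$.
\item If $\alpha\in\Sigma_\rho$, the reflection $s_\alpha$ is realized in $M_\alpha$ and fixes $\rho$, and $\rho$ induces irreducibly to $M_\alpha$. The only real pole of either operator is a simple pole at $0$. On the real line, $j_\alpha$ has a double pole at $0$, simple zeros at two points $\pm\kappa_\alpha$ with $\kappa_\alpha>0$, and no other zero or pole.
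\end{itemize}
There is thus a unique function $n_\alpha$ of $t_\alpha$, analytic and nonzero near $\R$ and positive at $0$, such that
\[
n_\alpha^2\,j_\alpha=\begin{cases}1-\kappa_\alpha^2/t_\alpha^2,&\alpha\in\Sigma_\rho,\\ 1,&\alpha\notin\Sigma_\rho.\end{cases}
\]
Let $\sigma$ be an irreducible representation of $L\supseteq M$ with cuspidal support $\rho_\xi$, where $\xi$ is real. Put
\[\tJ_{Q'|Q}(\sigma,\lambda)=\prod_\alpha n_\alpha(\xi+\lambda)\cdot J_{Q'|Q}(\sigma_\lambda),\]
where $\alpha$ runs over the reduced roots of $A_M$ in $U_Q\cap U_{\bar Q'}$. At each real $\lambda$, the operators $\tJ$ and $J$ differ by a unit.

\begin{theorem}\label{thm:cartan}
There is an exact $\C$-linear autoequivalence $\Theta$ of the category of representations of $G$ of finite length with the following properties.
\begin{enumerate}
\item[(a)] For every parabolic subgroup $Q=LU_Q$ and every irreducible representation $\tau$ of $L$, we have $\Theta I_Q\tau\cong I_{\bar Q}\tau^h$. In particular, $\Theta\pi\cong\pi^h$ for irreducible $\pi$.
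\item[(b)] Let $\sigma$ be an irreducible unitary representation of a semistandard $L$. Let $\fb\subseteq\fa_L^*$ lie in no root hyperplane, and let $\nu\in\fb$. There are isomorphisms
\[\Theta I_Q(\sigma\otimes\cO_\nu)\cong I_{\bar Q}(\sigma\otimes\cO_{-\nu}),\qquad Q\in\cP(L),\]
under which $\Theta$ acts on morphisms by
\begin{equation}\label{eq:rules}
f(\lambda)\mapsto f(-\lambda),\qquad \tJ_{Q'|Q}\mapsto\tJ_{\bar Q'|\bar Q},\qquad \ell(k,\varphi)\mapsto\ell(k,\varphi).
\end{equation}
Here $f\in\cO_\nu$, the element $k\in N_K$ preserves $L$, $\fb$ and $\nu$, and $\varphi\colon k\sigma\to\sigma$ is any isomorphism.
\end{enumerate}
\end{theorem}

The last rule in \eqref{eq:rules} requires slightly more general groups. In the rest of this section, $L^+$ is a group generated by a semistandard Levi subgroup $L$ and one element of $N_K$ normalizing $L$. Thus $L^+/L$ is finite and cyclic. We construct $\Theta$ for every such group, including $G$ itself.

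\subsection{Projective objects}
Take $M\subseteq L$ and $\rho$ as above, a parabolic subgroup $P$ of $L$ with Levi factor $M$, and $\xi\in\fa_M^*$. Using power series on all of $\fa_{M,\C}^*$, put
\[\Pi(P,\rho,\xi)=\Ind_P^{L^+}(\rho\otimes\cO_\xi).\]
By Bernstein's second adjointness, $\Hom(\Pi(P,\rho,\xi),\pi)$ is the multiplicity space of the generalized $\rho_\xi$-component of $r_{\bar P}\pi$. These objects therefore form a system of projective generators for the representations of finite length.

By the geometric lemma, a meromorphic map between two of them is a sum of terms $f\,\tJ_{P'|kP}\,\ell(k,\varphi)$ with $k\in N_K\cap L^+$. There is one term for each coset $kM$ that matches the data, and these terms are independent. In a composition of two operators $\tJ$, each wall of $\Sigma_\rho$ crossed twice contributes the factor $1-\kappa_\alpha^2/t_\alpha^2$, and other walls contribute nothing. This factor is even. Hence the assignment
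\begin{equation}\label{eq:objects}
\Pi(P,\rho,\xi)\mapsto\Pi(\bar P,\rho,-\xi),
\end{equation}
together with the rules \eqref{eq:rules}, defines an involution $\Theta$ on meromorphic maps. We must show that it preserves regularity.

Fix $P$ and $\rho$, and compute $\Sigma_\rho$ in $L$. Let $W_\rho$ be the stabilizer of $\rho$ in $N_{L^+}(M)/M$. It is the semidirect product of the reflection group $W^\circ$ of $\Sigma_\rho$ and the stabilizer of the $P$-positive roots $\Sigma_\rho^+$. The operators $\ell(k,\varphi)$ form a central extension $\widetilde W$ of $W_\rho$ by $\C^\times$. Put
\[R_{P''|P'}=\prod_\alpha\frac{t_\alpha}{t_\alpha-\kappa_\alpha}\cdot\tJ_{P''|P'},\]
where $\alpha\in\Sigma_\rho$ is positive for $P''$ and negative for $P'$. These operators compose transitively. So $T_w=R_{P|wP}\,\ell(w)$ is multiplicative in $w\in\widetilde W$.

For $\alpha\in\Sigma_\rho$, the operator $R\,\ell(s_\alpha)$ of the group $M_\alpha$ is regular at $t_\alpha=0$, where it is an automorphism of an irreducible representation. Exactly one lift of $s_\alpha$ makes it the identity, and we denote this lift by $s_\alpha$ again. These lifts are involutions and are permuted by conjugation. They therefore satisfy the braid relations, and $\widetilde W=W^\circ\rtimes\widetilde\Omega$, where $\widetilde\Omega$ is the stabilizer of $\Sigma_\rho^+$.

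For simple $\alpha\in\Sigma_\rho^+$ and for $\omega\in\widetilde\Omega$, put
\[N_{s_\alpha}=\tJ_{P|s_\alpha P}\,\ell(s_\alpha)+\frac{\kappa_\alpha}{t_\alpha}
=T_{s_\alpha}-\frac{\kappa_\alpha}{t_\alpha}\,(T_{s_\alpha}-1),\qquad N_\omega=T_\omega .\]
The first expression for $N_{s_\alpha}$ is regular away from $t_\alpha=0$. The second is regular along $t_\alpha=0$, because $T_{s_\alpha}$ is the identity there. The operator $N_\omega$ is regular because it crosses no wall of $\Sigma_\rho$. By Lusztig's identities \cite[\S5]{Lus}, these operators extend to a homomorphism $w\mapsto N_w$ on $\widetilde W$, and
\begin{equation}\label{eq:cross}
N_{s_\alpha}f-(s_\alpha f)N_{s_\alpha}=\kappa_\alpha\,(f-s_\alpha f)/t_\alpha .
\end{equation}

\begin{lemma}\label{lem:end}
Let $\Xi\subset\fa_M^*$ be a $W_\rho$-orbit and $\Pi_P=\bigoplus_{\xi\in\Xi}\Pi(P,\rho,\xi)$. Then $\End(\Pi_P)$ is free over $\prod_\xi\cO_\xi$, with a basis consisting of one $N_w$ for each element of $W_\rho$.
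\end{lemma}

\begin{proof}
Let $d(w)$ be the total dimension of the root spaces separating $P$ from $wP$. If $\alpha\in\Sigma_\rho$ separates them, reflecting a gallery in its wall shows that $d(s_\alpha w)<d(w)$. Expanding a reduced word, we find that $N_w$ equals $\tJ_{P|wP}\,\ell(w)$ plus terms with smaller $d$.

Let $\sum f_w\,\tJ_{P|wP}\,\ell(w)$ be regular, and choose $w$ with $f_w\ne0$ and $d(w)$ maximal. The term of $w$, followed by evaluation at $1$, is an integral over the cell $P\backslash Pw^{-1}P$, which has dimension $d(w)$. The closures of the other cells that occur do not meet this cell. Testing on sections supported near one of its points shows that $f_w$ is regular. Subtract $f_wN_w$ and repeat.
\end{proof}

The rules \eqref{eq:rules} send the operators $N_w$ for $P$ to the operators $N_w$ for $\bar P$. So $\Theta$ maps $\End(\Pi_P)$ to regular maps. Any other projective generator with the same cuspidal support is isomorphic to a summand of $\Pi_P$, through an operator $\tJ\,\ell(k,\varphi)$ that crosses no wall of $\Sigma_\rho$. The image under $\Theta$ of such an isomorphism has the same form. Thus $\Theta$ preserves regularity, and it extends by projective presentations to an exact autoequivalence.

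\subsection{Compatibilities}\label{sec:compat}
The following properties hold on projective generators, as explained in each case. By exactness they hold in general.

\emph{Induction.} Induction through $Q$ sends $\Pi(P,\rho,\xi)$ to $\Pi(PU_Q,\rho,\xi)$ and preserves the three kinds of operators in \eqref{eq:rules}. Hence $\Theta I_Q\cong I_{\bar Q}\Theta$. The same holds for induction between groups of the form $L^+$.

\emph{Conjugation.} The construction is invariant under $N_K$. So $\Theta(k\tau)\cong k\,\Theta\tau$, and $\Theta$ preserves translation by $k$. If $\tau$ is a representation of $L^+=\langle L,k\rangle$, then $\Theta\tau$ restricts to $\Theta(\tau|_L)$, with $k$ acting by the image under $\Theta$ of the isomorphism defined by $\tau(k)$. Indeed, this isomorphism gives the action of $\ell(k,1)$ on the spaces $\Hom(\Pi,\tau)$.

\emph{Twisting.} The family $\Pi(P,\rho,\xi)\widehat\otimes\cO_\nu$ of $L$ is obtained from $\Pi(P,\rho,\xi+\nu)$ by extending scalars along the addition map. This respects the operators $\tJ$ and $\ell(k,\varphi)$ of $L$, since $\fb$ is orthogonal to the roots of $L$ and $e^\lambda$ is trivial on $K\cap L$. Hence $\Theta(\tau\otimes\cO_\nu)\cong\Theta\tau\otimes\cO_{-\nu}$, with $f(\lambda)$ going to $f(-\lambda)$. Likewise $\Theta(\tau_\nu)\cong(\Theta\tau)_{-\nu}$, also for $L^+$ when it fixes $\nu$.

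\emph{Intertwining operators.} Let $\Delta$ be the product of the $t_\alpha$ over the roots of $\Sigma_\rho$, now computed in $G$, that occur in $U_Q\cap U_{\bar Q'}$. On inductions of the projective generators of $L$, the operator $\Delta\tJ$ is regular and commutes with all maps induced from $L$. It defines a natural transformation $I_Q\to I_{Q'}$, and $\Theta$ carries it to the corresponding transformation $I_{\bar Q}\to I_{\bar Q'}$. On $\sigma\otimes\cO_\nu$ it equals $\Delta(\xi+\lambda)\tJ_{Q'|Q}(\sigma,\lambda)$, by functoriality of the intertwining integral. The scalar $\Delta(\xi+\lambda)$ is nonzero when $\fb$ lies in no root hyperplane, and $\Theta$ carries it to the corresponding scalar. We may therefore cancel it.

\subsection{Irreducible representations}
We use the following theorem of Solleveld \cite[Thm.~6.5(c)]{Sol10}. Consider a graded Hecke algebra with Weyl group $W^\circ$ and real parameters, extended by a finite group $\Omega$ of diagram automorphisms. Then its irreducible tempered modules with real central character have linearly independent restrictions to $W^\circ\rtimes\Omega$. The action of $\Omega$ need not be faithful: one can adjoin a faithful real representation of $\Omega$ to the underlying space and let the new coordinates act by zero.

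\begin{proposition}\label{prop:irr}
If $\pi$ is a representation of $L^+$ whose restriction to $L$ is irreducible, then $\Theta\pi\cong\pi^h$.
\end{proposition}

\begin{proof}
Suppose first that $\pi|_L$ is tempered. Choose a finite subgroup $\Omega\subset\widetilde\Omega$ that maps onto $\widetilde\Omega/\C^\times$. By \eqref{eq:cross} and Lemma \ref{lem:end}, the space $E_P(\pi)=\Hom(\Pi_P,\pi)$ is an irreducible module, with real weights, for the graded Hecke algebra of $\Sigma_\rho$ extended by $\Omega$. This module determines $\pi$.

Its weights do not change if $P$ is replaced by a parabolic subgroup $P'$ defining the same $\Sigma_\rho^+$. By Casselman's criterion they are nonpositive on the chambers of all such $P'$, hence on the chamber of $\Sigma_\rho^+$. So $E_P(\pi)$ is tempered. By \eqref{eq:objects} and the same criterion, $\Theta\pi$ is tempered too.

As modules for $W^\circ\rtimes\Omega$ acting through the $N_w$, the spaces $E_{\bar P}(\Theta\pi)$ and $E_P(\pi)$ coincide. Let $w_0$ be the longest element of $W^\circ$. Then $R_{\bar P|w_0P}\,\ell(w_0)$ is a regular isomorphism $\Pi_P\to\Pi_{\bar P}$, and it carries $N_w$ to $N_{w_0ww_0}$. Hence $E_{\bar P}(\Theta\pi)$ and $E_{\bar P}(\pi)$ have isomorphic restrictions to $W^\circ\rtimes\Omega$. Solleveld's theorem gives $\Theta\pi\cong\pi\cong\pi^h$.

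In general, let $(Q,\tau,\nu)$ be semistandard Langlands data for $\pi|_L$, with Levi subgroup $L_1$. By their uniqueness, we can choose the generator $k\in N_K$ of $L^+/L$ so that it fixes them. The representation $\tau$ extends to $L_1^+=\langle L_1,k\rangle$, and $L_1^+/L_1=L^+/L$. For a suitable extension, $\pi$ is the unique irreducible quotient of the representation induced from $\tau_\nu$ through $Q$. By the tempered case and \S\ref{sec:compat}, $\Theta\pi$ is the unique irreducible quotient of the representation induced from $\tau_{-\nu}$ through $\bar Q$. The operator $J_{Q|\bar Q}$ identifies this quotient with the unique irreducible subrepresentation of the one induced from $\tau_{-\nu}$ through $Q$. That subrepresentation is $\pi^h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
Part (a) follows from Proposition \ref{prop:irr} and compatibility with induction. For (b), fix an isomorphism $\Theta\sigma\cong\sigma^h\cong\sigma$. Then \S\ref{sec:compat} gives the required isomorphisms and the first two rules. A multiple of $\varphi$ extends $\sigma$ to a unitary representation of $\langle L,k\rangle$, and $\Theta$ fixes this extension by Proposition \ref{prop:irr}. The isomorphism $\Theta\sigma\cong\sigma$ is unique up to a scalar, so it carries $\Theta\varphi$ to $\varphi$. This gives the third rule.
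\end{proof}

\section{The Schwartz space of a symmetric pair}

Let $\theta$ be an involution of $G$ defined over $F$. Put $H=G^\theta$, $X=H\backslash G$ and $\cS=C_c^\infty(X)$. Then
\begin{equation}\label{eq:frob}
\dim\Hom_G(\cS,\pi)=m(\pi^\vee).
\end{equation}

\subsection{The Paley--Wiener theorem}
A parabolic subgroup $Q$ is \emph{$\theta$-split} if $\theta(Q)$ is opposite to it. Put $L=Q\cap\theta(Q)$. Let $\fb_L\subseteq\fa_L^*$ and $A_L^-\subseteq A_L$ be the largest subspace and subtorus on which $\theta$ acts by inversion. Then $L$ is the centralizer of $A_L^-$. The $\theta$-split members of $\cP(L)$ correspond to the chambers of $\fb_L$, and we denote their set by $\cP^\theta(L)$. From now on all families are taken along $\fb_L$.

A Weyl element fixing $\fb_L$ pointwise lies in $L$. The geometric lemma therefore gives the following, for irreducible $\sigma$, for $Q,Q'\in\cP(L)$ and for generic $\lambda\in\fb_{L,\C}$.
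\begin{itemize}
\item[$(*)$] Exactly one constituent of $r_{Q'}I_Q\sigma_\lambda$ has $A_L^-$ acting by $e^\lambda$ times a character independent of $\lambda$. It is $\sigma_\lambda$.
\end{itemize}
In particular, if $\sigma$ is unitary, then $I_Q\sigma_\lambda$ is irreducible for generic imaginary $\lambda$.

The set $HQ$ is open and $H\cap Q=H\cap L$. Functions supported on this orbit give an embedding of $\cS_L=C_c^\infty((H\cap L)\backslash L)$ in $r_Q\cS$. Second adjointness turns it into a map
\[e_Q\colon I_{\bar Q}\cS_L\to\cS .\]
Every open orbit $HgQ$ contributes to $r_Q\cS$ in the same way, since $gQg^{-1}$ is then $\theta$-split.

An irreducible unitary representation $\sigma$ of $L$ is \emph{$X$-cuspidal} if it can be realized by functions on $(H\cap L)\backslash L$ with compact support modulo the centre. Integration against a realization gives a polynomial family of maps $\eta_\lambda\colon\cS_L\to\sigma_\lambda$. These representations and their twists make up a direct summand $\cS_L^{\rm cusp}$ of $\cS_L$. Its completion at a point of the Bernstein variety is a finite direct sum of families $\sigma\otimes\cO_\nu$, with $\nu\in\fb_L$, and the maps $\eta$ are the projections.

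\begin{theorem}[\cite{BD,Del18,DHS}]\label{thm:pw}
Let $\sigma$ be $X$-cuspidal, with a fixed realization.
\begin{enumerate}
\item[(a)] For generic $\lambda$, every $L$-map from the open-orbit part of $r_Q\cS$ to $\sigma_\lambda$ extends uniquely to $r_Q\cS$. The map equal to $\eta_\lambda$ on $\cS_L$ and to zero on the other open orbits defines a rational family $p_Q(\lambda)\colon\cS\to I_Q\sigma_\lambda$.
\item[(b)] The subspaces $e_Q(I_{\bar Q}\cS_L^{\rm cusp})$ span $\cS$. The maps $p_Q$, for all $Q$, all $\sigma$ and all realizations, have no common kernel.
\item[(c)] Let $Q'$ be $\theta$-split with Levi factor $L'$. On $I_{\bar Q}\cS_L^{\rm cusp}$, any composite $p_{Q'}e_Q$ is a finite, possibly empty, sum of $G$-maps. Each summand is equivariant with respect to an isomorphism $A_L^-\to A_{L'}^-$ induced by an element of $G$.
\item[(d)] Suppose that $\Hom_G(\cS,I_Q\sigma_\lambda)$ is generically one-dimensional. Then, for $f\in\cS$ and imaginary $\lambda$, the norms $\|p_Q(\lambda)f\|$ for the various $Q\in\cP^\theta(L)$ agree, up to positive constants depending only on the measures.
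\end{enumerate}
\end{theorem}

Part (a) is due to Blanc and Delorme \cite{BD}. Parts (b) and (c) are the Paley--Wiener theorem for $\cS$ and the decomposition into cuspidal scattering maps in \cite{DHS}, which builds on \cite{SV}. There the $e_Q$ are the maps from the boundary degenerations, and the normalized constant terms are the maps $J_{Q|\bar Q}^{-1}p_Q$. Part (d) is the Maass--Selberg relation \cite{Del18}, that is, the unitarity of the scattering operators, in the case of a one-dimensional multiplicity space.

We also use that each Bernstein component of $\cS$ is finitely generated \cite{Del10,AAG}. Consequently, (b) remains true for the completion $\widehat\cS_z$ at any point $z$ of the Bernstein variety.

\subsection{Consequences of unitary multiplicity one}
For the rest of this section and in the next one, assume GP3. Let $\sigma$ be an $X$-cuspidal representation of $L$. Then $\Hom_G(\cS,I_Q\sigma_\lambda)$ is generically one-dimensional. By Theorem \ref{thm:pw}(a), the realization of $\sigma$ is unique up to a scalar, and no open orbit other than $HQ$ carries a realization of $\sigma$.

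\begin{lemma}\label{lem:conj}
Let $\sigma'$ be an $X$-cuspidal representation of $L'$. If $g\in G$ conjugates $(A_L^-,\sigma)$ to $(A_{L'}^-,\sigma')$, then $g\in HL$.
\end{lemma}

\begin{proof}
Take $Q\in\cP^\theta(L)$. Then $Q'=gQg^{-1}$ lies in $\cP^\theta(L')$, and the open orbit $HgQ=HQ'g$ carries a realization of $\sigma$. So $g=hq$ with $h\in H$ and $q\in Q$. Now $hLh^{-1}=Q'\cap\theta(Q')=L'$. Thus $q$ normalizes $L$, and so $q\in L$.
\end{proof}

For $Q,Q'\in\cP^\theta(L)$, multiplicity one gives a unique meromorphic multiple $B_{Q'|Q}$ of $J_{Q'|Q}$ with $p_{Q'}=B_{Q'|Q}\,p_Q$. These operators compose transitively. We use the letter $\alpha$ for oriented walls in $\fb_L$, and $-\alpha$ for the opposite orientation.

\begin{lemma}\label{lem:wall}
Let $Q$ and $Q'$ be adjacent across $\alpha$, with $Q$ on the positive side. Up to a positive constant, $B_{Q'|Q}=\beta_\alpha J_{Q'|Q}$ for a function $\beta_\alpha$ that depends only on $\alpha$ and is invariant under translation along the wall. The function $\beta_{-\alpha}(-\lambda)/\beta_\alpha(\lambda)$ is regular and nonzero at every real point.
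\end{lemma}

\begin{proof}
Let $Q_\alpha\supset Q,Q'$ be the $\theta$-split parabolic subgroup attached to the common face. Its Levi factor $L_\alpha$ depends only on the wall. By Frobenius reciprocity, $p_Q$ gives a map $r_{Q_\alpha}\cS\to I_{Q\cap L_\alpha}\sigma_\lambda$. Its restriction to $\cS_{L_\alpha}$ is the map $p_{Q\cap L_\alpha}$ of the pair $(L_\alpha,H\cap L_\alpha)$, because the two agree on the open orbits. The operator $J_{Q'|Q}$ is induced from $L_\alpha$, so $\beta_\alpha$ can be computed in $L_\alpha$.

For $\mu$ in the wall, multiplication by $e^\mu$ acts on $\cS_{L_\alpha}$ and shifts $\lambda$ by $\mu$. This proves the translation invariance.

The adjoint of $J_{Q'|Q}(\lambda)$ is a positive multiple of $J_{Q|Q'}(-\bar\lambda)$. By Theorem \ref{thm:pw}(d), $\beta_{-\alpha}(-\lambda)$ is therefore a positive multiple of $\overline{\beta_\alpha(\bar\lambda)}$. A meromorphic function of one variable and its conjugate have the same order at each real point.
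\end{proof}

\subsection{A presentation of the completed Schwartz space}
A \emph{datum} is a triple $d=(L,\sigma,\nu)$, with $\sigma$ an $X$-cuspidal representation of $L$ and $\nu\in\fb_L$. It lies over $z$ if $\sigma_\nu$ has cuspidal support $z$. For $Q\in\cP^\theta(L)$, put
\[\Lambda_Q=I_Q(\sigma\otimes\cO_\nu),\qquad V_Q=\Lambda_Q\otimes\cK_\nu .\]
Let $\Gamma$ be the stabilizer of $(\sigma,\nu)$ in $N_H(L)/(H\cap L)$. It is finite and acts faithfully on $\fb_L$.

Let $h\in H$ represent $\gamma\in\Gamma$. Since the realization is unique up to a scalar, some isomorphism $\varphi\colon h\sigma\to\sigma$ carries the transported maps $\eta$ to the maps $\eta$. Hence a positive multiple $C_\gamma\colon V_Q\to V_{\gamma Q}$ of $\ell(h,\varphi)$ satisfies $C_\gamma p_Q=p_{\gamma Q}$. The isomorphism $\varphi$ does not depend on $Q$. Since the image of $p_Q$ spans $V_Q$, the $C_\gamma$ form a semilinear action of $\Gamma$ commuting with the operators $B$.

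Fix $Q_0\in\cP^\theta(L)$ and define
\begin{equation}\label{eq:Md}
\cM_d=\Bigl(\sum_{\gamma\in\Gamma}B_{Q_0|\gamma Q_0}C_\gamma\Bigr)
\Bigl(\sum_{Q\in\cP^\theta(L)}B_{Q_0|Q}\,J_{Q|\bar Q}\,\Lambda_{\bar Q}\Bigr)\subset V_{Q_0}.
\end{equation}
Up to isomorphism, this does not depend on $Q_0$.

\begin{proposition}\label{prop:present}
We have $\widehat\cS_z\cong\bigoplus_d\cM_d$, where $d$ runs over the $H$-conjugacy classes of data over $z$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:pw}(b), the module $\widehat\cS_z$ is spanned by the images $e_Q(\Lambda_{\bar Q})$, for all $d$ and $Q$. It embeds in $\bigoplus_dV_{Q_0}$ through the maps $p_{Q_0}$. It remains to compute the composites.

Consider a nonzero summand, as in Theorem \ref{thm:pw}(c), of the composite from $d$ to $d'$. It is equivariant for conjugation by some $g\in G$. Comparing central characters gives $g\nu=\nu'$, and $(*)$ gives $g\sigma\cong\sigma'$. By Lemma \ref{lem:conj} we may take $g\in H$. So the composite vanishes for inequivalent data.

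For $d'=d$ we get $p_{Q_0}e_Q=\sum_{\gamma\in\Gamma}\Phi_\gamma$, where $\Phi_\gamma$ is $\gamma$-semilinear. Such a decomposition is unique, and the image of $p_{Q_0}$ is fixed by $B_{Q_0|\gamma Q_0}C_\gamma$. Hence $\Phi_\gamma=B_{Q_0|\gamma Q_0}C_\gamma\Phi_1$.

By $(*)$, the linear part of $p_Qe_Q$ is $cJ_{Q|\bar Q}$ for some $c\in\cK_\nu$. Under the two adjunctions, $p_Qe_Q$ gives an $L$-map $\sigma\otimes\cO_\nu\to\sigma\otimes\cK_\nu$, which is the inclusion by the definitions of $e_Q$ and $p_Q$. The terms with $\gamma\neq1$ contribute nothing to it, since an $L$-map commutes with $A_L^-$. The operator $J_{Q|\bar Q}$ contributes a nonzero constant, since the unit of the second adjunction is the inclusion of the open Bruhat cell. So $c$ is a nonzero constant, and $\Phi_1=c\,B_{Q_0|Q}J_{Q|\bar Q}$.
\end{proof}

\section{The theorem of equivalence}

\begin{proposition}\label{prop:key}
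For every datum, $\Theta\cM_{(L,\sigma,\nu)}\cong\cM_{(L,\sigma,-\nu)}$.
\end{proposition}

\begin{proof}
Replacing $\theta$ by a $G$-conjugate does not change the isomorphism class of either module. So we may assume that $L$ is semistandard. We may use $\tJ$ in place of $J$ in \eqref{eq:Md} and in Lemma \ref{lem:wall}: the normalizing factor is a unit at real points, and for adjacent chambers it depends only on the wall and is invariant along it. Write $b_\alpha$ for the resulting replacement of $\beta_\alpha$.

\textbf{Step 1: reduction to scalars.} Let $\Lambda_Q$, $V_Q$, $B$ and $C$ refer to the datum $(L,\sigma,-\nu)$. By Theorem \ref{thm:cartan}(b), applying $\Theta$ to the operators of $(L,\sigma,\nu)$ gives a second system of operators $B'_{Q'|Q}$, $C'_\gamma$ on the same spaces $V_Q$. It also carries the lattice $\tJ_{\bar Q|Q}I_Q(\sigma\otimes\cO_\nu)$ to $\tJ_{Q|\bar Q}\Lambda_{\bar Q}$. By exactness, $\Theta\cM_{(L,\sigma,\nu)}$ is given by \eqref{eq:Md} with $B'$ and $C'$ in place of $B$ and $C$. It therefore suffices to find units $f_Q\in\cO_{-\nu}^\times$ such that
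\begin{equation}\label{eq:gauge}
f_{Q'}B'_{Q'|Q}=B_{Q'|Q}f_Q,\qquad f_{\gamma Q}C'_\gamma=C_\gamma f_Q .
\end{equation}

\textbf{Step 2: the operators $B$.} For chambers adjacent across $\alpha$ we have, up to positive constants,
\[B_{Q'|Q}=b_\alpha(\lambda)\tJ_{Q'|Q},\qquad B'_{Q'|Q}=b_{-\alpha}(-\lambda)\tJ_{Q'|Q}.\]
By Lemma \ref{lem:wall}, the ratio $B'/B$ is a unit. Both systems compose transitively, so there are units $f_Q$ satisfying the first equation of \eqref{eq:gauge}.

Let $\epsilon_\alpha$ be the value of this ratio at $-\nu$, divided by its absolute value. Transitivity gives $\epsilon_{-\alpha}=\epsilon_\alpha^{-1}$. Since $C_\gamma$ commutes with the operators $B$, the function $b_{\gamma\alpha}(\gamma\lambda)$ is a positive multiple of $b_\alpha(\lambda)$. Hence $\epsilon_{\gamma\alpha}=\epsilon_\alpha$.

If $\gamma\alpha=-\alpha$ for some $\gamma\in\Gamma$, then $\gamma\lambda+\lambda$ lies in the wall for all $\lambda$. In that case $b_{-\alpha}(-\lambda)$ is a positive multiple of $b_\alpha(\lambda)$, and $\epsilon_\alpha=1$.

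We can therefore choose square roots $\epsilon_\alpha^{1/2}$ that are $\Gamma$-invariant and are inverted by $\alpha\mapsto-\alpha$. Their product over the walls positive on $Q$ takes the same value at $Q$ and at $\gamma Q$. This says that the product of the $\epsilon_\alpha$ over the walls crossed from $Q$ to $\gamma Q$ equals $1$. Thus
\begin{equation}\label{eq:positive}
(f_{\gamma Q}/f_Q)(-\nu)>0 .
\end{equation}

\textbf{Step 3: the group $\Gamma$.} Write a representative of $\gamma$ as $h=kl$, with $k\in N_K$ and $l\in L$. Translation by $l$ acts through $\sigma_\lambda(l)\delta_Q^{1/2}(l)$, where $\delta_Q$ is the modulus character. So $C_\gamma$ is the product of an operator $\ell(k,\varphi')$ and a function that is positive for real $\lambda$. Here $\varphi'$ is the same for all $Q$ and for both signs of $\nu$. By the third rule of \eqref{eq:rules}, the ratio $C'_\gamma/C_\gamma$ is a unit with a positive value at $-\nu$.

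Define units $c_\gamma$ by $f_{\gamma Q}C'_\gamma f_Q^{-1}=c_\gamma C_\gamma$. They do not depend on $Q$, because both actions commute with the operators $B$. They form a cocycle of $\Gamma$, so $\gamma\mapsto c_\gamma(-\nu)$ is a character of a finite group. This character is positive by \eqref{eq:positive}, hence trivial. It follows that $a=\sum_\gamma c_\gamma$ is a unit, and $c_\gamma=a/\gamma(a)$. The units $f_Q/a$ satisfy both equations of \eqref{eq:gauge}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a connected reductive group over $F$ and $H=G^\theta$ for an involution $\theta$. If $(G,H)$ satisfies GP3, then $m(\pi)=m(\pi^\vee)$ for every irreducible $\pi$. In particular, GP1 and GP2 are equivalent for $(G,H)$.
\end{theorem}

\begin{proof}
Let $z$ and $z^h$ be the cuspidal supports of $\pi$ and $\pi^h$. Since $(\sigma_\nu)^h\cong\sigma_{-\nu}$, changing the sign of $\nu$ is a bijection between the data over $z$ and those over $z^h$. Propositions \ref{prop:present} and \ref{prop:key} give $\Theta\widehat\cS_z\cong\widehat\cS_{z^h}$. By Theorem \ref{thm:cartan}(a),
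\[\Hom_G(\cS,\pi)=\Hom_G(\widehat\cS_z,\pi)\cong\Hom_G(\widehat\cS_{z^h},\pi^h)=\Hom_G(\cS,\pi^h).\]
By \eqref{eq:frob}, this says that $m(\pi^\vee)=m(\bar\pi)=m(\pi)$. If GP2 holds, then so does GP3, and \eqref{eq:gross} becomes $m(\pi)^2\le1$.
\end{proof}

\section{A counterexample among unimodular subgroups}

Let $P_1\subset\PGL_3$ and $P_2\subset\PGL_9$ be the block upper triangular subgroups of types $(2,1)$ and $(4,5)$. Define characters of them, both onto $F^\times$, by
\[\omega_1(g,t)=t^{-2}\det g,\qquad\omega_2(g,g')=(\det g)^5(\det g')^{-4}.\]
The modulus character of $P_i$ is $|\omega_i|$. Let $T$ be the diagonal torus of $\PGL_3$, and put
\[H=\{(h_1,h_2)\in TU_{P_1}\times P_2\;:\;\omega_1(h_1)\,\omega_2(h_2)=1\}.\]
The modulus character of $H$ is $|\omega_1\omega_2|=1$.

\begin{theorem}\label{thm:counter}
The pair $(\PGL_3\times\PGL_9,H)$ satisfies GP2, but $m(\pi)=2$ for some irreducible $\pi$.
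\end{theorem}

We use the notation $\times$ and the results on segments of \cite{Zel}. For a character $\chi$ of $F^\times$, put
\[I(\chi)=I_{P_2}(\chi\circ\omega_2)=(\chi^5\circ\det)\times(\chi^{-4}\circ\det).\]
Call $\chi$ \emph{special} if $\chi^3=|\cdot|^{\pm1/2}$.

\begin{lemma}\label{lem:nine}
Let $\pi_2$ be an irreducible representation of $\PGL_9$. Its coinvariants under $\ker\omega_2$ vanish unless $\pi_2$ embeds in some $I(\chi)$. In that case $\chi$ is unique, and the coinvariants are the character $(|\cdot|^{1/2}\chi)\circ\omega_2$. If $\chi$ is special, the coinvariants of $\pi_2^\vee$ vanish.
\end{lemma}

\begin{proof}
The coinvariants form a finite-dimensional representation of $F^\times$, whose one-dimensional quotients correspond to embeddings $\pi_2\to I(\chi)$.

The representation $I(\chi)$ is attached to two segments, of lengths $4$ and $5$. It is irreducible unless they are linked, in which case it is a nonsplit extension of two distinct irreducible representations. The cuspidal support determines the two segments, and hence $\chi$, unless they are juxtaposed. In that case there are two values of $\chi$, and the socle is one-dimensional for exactly one of them. So $\chi$ is unique, and the embedding is unique up to a scalar.

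Now deform $\chi$ by an unramified character over $\C[\varepsilon]/\varepsilon^2$. The characters in the two segments move with speeds $5$ and $-4$, so the speeds of equal characters never add up to zero. The Bernstein centre therefore acts on the deformation of $I(\chi)$ through a surjection onto $\C[\varepsilon]/\varepsilon^2$. Any map from $\pi_2$ to this deformation is killed by $\varepsilon$, so the coinvariants contain no Jordan block.

If $\chi$ is special, then $\chi^9=|\cdot|^{\pm3/2}$, and the segments are linked but not juxtaposed. So $\pi_2^\vee$ is the irreducible quotient of $I(\chi^{-1})$. It does not embed in $I(\chi^{-1})$, and its cuspidal support excludes every other $I(\chi')$.
\end{proof}

When $\pi_2\subseteq I(\chi)$, the lemma gives
\[m(\pi_1\otimes\pi_2)=m_1(\pi_1,\chi):=\dim\Hom_T(r_{P_1}\pi_1,\chi\circ\omega_1).\]

\begin{lemma}\label{lem:three}
For irreducible $\pi_1$ we have $m_1(\pi_1,\chi)\le2$, and $m_1(\pi_1,\chi)\le1$ unless $\chi$ is special. For $\chi=|\cdot|^{1/6}$ and $\pi_1=\chi\St\times\chi^{-2}$, the value is $2$.
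\end{lemma}

\begin{proof}
Regard $\pi_1$ as a representation of $\GL_3$, and put $\psi=\chi^{-2}$. Let $\tau$ be the largest quotient of $r_{P_1}\pi_1$ on which $\GL_1$ acts by $\psi$. Then $\tau'=\chi^{-1}\tau$ is a representation of $\PGL_2$, and $m_1$ counts its linear forms invariant under the diagonal torus. An irreducible representation of $\PGL_2$ has at most one such form, and a nontrivial character has none. Assume that $\tau\neq0$.

If $\psi$ occurs once in the cuspidal support of $\pi_1$, embed $\pi_1$ in $\tau_0\times\psi$ for an irreducible quotient $\tau_0$ of $\tau$. The geometric lemma gives $\tau=\tau_0$. Otherwise the support is $\{\mu,\psi,\psi\}$ with $\mu=\chi^4$.

If $\mu=\psi$, then $\pi_1=\psi\times\psi\times\psi$. By Frobenius reciprocity its minimal Jacquet module has a simple cosocle. It is thus a cyclic module over $\C[[x_1,x_2,x_3]]$, killed by the symmetric series without constant term. Its quotient by $x_3$ has dimension at most $2$, so $\tau$ is irreducible.

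If $\mu\ne\psi$, the generalized $(\mu,\psi,\psi)$-component of the minimal Jacquet module is either zero or the product of $\mu$ with the Jacquet module of $\psi\times\psi$. The last factor $\GL_1$ does not act semisimply on the latter. So the exponent $(\mu,\psi)$ occurs at most once in $\tau$, and $\tau$ is irreducible unless $\chi^6=|\cdot|^{\pm1}$.

In that remaining case, $\pi_1$ is the product of $\psi$ with a character of $\GL_2$ or a twisted Steinberg representation, and the exponent $(\psi,\mu,\psi)$ occurs once. The constituents of $\tau'$ are then among $\zeta\circ\det$ and $\zeta\St$, each at most once, where $\zeta=\chi^3|\cdot|^{\mp1/2}$. This proves both bounds.

For the stated example, the exponents of $\pi_1$ are $(\mu,\psi,\psi)$ twice and $(\psi,\mu,\psi)$ once. So $\tau'$ has the two constituents $1$ and $\St$, and $\St$ is a quotient by Frobenius reciprocity. The exponent of the trivial constituent gives a map $\tau'\to C^\infty(\mathbb P^1(F))$ that is nonzero on that constituent. Hence $\tau'$ is $C^\infty(\mathbb P^1(F))$ or $1\oplus\St$. In the first case, evaluation at $0$ and at $\infty$ gives two invariant forms. In the second case each summand has one, the form on $\St$ being the difference of these evaluations.
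\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
All multiplicities are at most $2$. If $m(\pi_1\otimes\pi_2)=2$, then $\pi_2$ embeds in $I(\chi)$ for a special $\chi$. Lemma \ref{lem:nine} then gives $m(\pi_1^\vee\otimes\pi_2^\vee)=0$, so GP2 holds. The value $2$ is attained by taking $\pi_1$ as in Lemma \ref{lem:three} and $\pi_2$ the socle of $I(|\cdot|^{1/6})$.
\end{proof}

\section{Linear and exceptional Gelfand pairs}

We use the terminology of \cite[\S7]{AG} and \cite[\S3]{Rub}. A symmetric pair is a \emph{GK-pair} if every $H$-bi-invariant distribution on $G$ is fixed by $g\mapsto\theta(g)^{-1}$. It is \emph{stable} if this map preserves the closed double cosets. Its \emph{descendants} are the pairs of centralizers $(G_x,H_x)$ of semisimple elements $x=g\theta(g)^{-1}$. We refer to \cite[Def.~7.4.2]{AG} for \emph{regularity}. It holds in particular if every admissible element fixes all $H$-invariant distributions on $\mathfrak p/\mathfrak p^H$, where $\mathfrak p$ is the $(-1)$-eigenspace of $\theta$.

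\begin{corollary}\label{cor:crit}
Every GK-pair over $F$, with $G$ connected, is a Gelfand pair. In particular, a stable pair whose descendants are all regular is a Gelfand pair.
\end{corollary}

\begin{proof}
A GK-pair satisfies GP2 by \cite[Cor.~8.1.6]{AG}, so Theorem \ref{thm:main} applies. The second statement follows from \cite[Thm.~7.4.5]{AG}.
\end{proof}

\begin{theorem}\label{thm:examples}
The pairs $(\GL_{a+b}(D),\GL_a(D)\times\GL_b(D))$, for any central division algebra $D$ over $F$ and any $a,b$, and the pairs $(E_6,F_4)$ and $(F_4,\Spin_9)$, with $E_6$ simply connected, are Gelfand pairs.
\end{theorem}

\begin{proof}
We check the hypotheses of Corollary \ref{cor:crit}. Stability holds if $H^1(F,H_x)$ is trivial for every descendant \cite[\S7.1]{AG}. Products of regular pairs are regular \cite[Prop.~7.4.4]{AG}.

For the linear pairs, decompose $D^{a+b}$ according to the simple factors of $F[x+x^{-1}]$. The parts on which $x=\pm1$ give linear pairs again. Each other part gives a pair $((\mathcal A\otimes_EE')^\times,\mathcal A^\times)$, where $\mathcal A$ is a central simple algebra over a field $E$ and $E'/E$ is quadratic \'etale. So $H_x$ is the unit group of a semisimple algebra, and its $H^1$ is trivial.

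Pairs of the second kind are regular by \cite[\S7.6]{AG}. A linear pair with equal blocks is nice, hence regular \cite[Cor.~5.2.7]{Aiz}. For unequal blocks, every $g$ with $g^{-1}\theta(g)$ central lies in $H$. Such a pair is pleasant in the sense of \cite{Rub}, hence regular.

For the exceptional pairs, the groups $H_x$ are forms of $F_4$, $\Spin_9$, $\Spin_8$ in the first case, and of $\Spin_9$, $\Spin_8$, $\Spin_7$ in the second. They are simply connected, so $H^1(F,H_x)$ is trivial by Kneser's theorem.

The two pairs themselves are pleasant. This is clear for $F_4$, which has trivial centre. For $E_6$, the involution inverts the centre, which has exponent $3$; so if $\theta(g)=zg$ with $z$ central, then $z^2g\in H$.

For each proper descendant, $\mathfrak p_x/\mathfrak p_x^{H_x}$ is zero or a quadratic space of dimension $8$ or $9$ with spin group $H_x$. Its only non-closed orbit consists of the nonzero isotropic vectors. An admissible element preserves the closed orbits by definition, so it preserves all orbits. It then fixes all invariant distributions by \cite[6.13, 6.15]{BZ}, and the descendant is regular.
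\end{proof}

\end{document}
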